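\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\calA}{{\mathcal A}}
\newcommand{\calB}{{\mathcal B}}
\newcommand{\calD}{{\mathcal D}}
\newcommand{\calG}{{\mathcal G}}
\newcommand{\calP}{{\mathcal P}}
\newcommand{\calQ}{{\mathcal Q}}
\newcommand{\calS}{{\mathcal S}}
\newcommand{\calT}{{\mathcal T}}
\newcommand{\calW}{{\mathcal W}}
\newcommand{\calX}{{\mathcal X}}
\newcommand{\vtn}{\vartheta_{\rm null}}
\newcommand{\vgn}{\calG_{\rm null}}
\newcommand{\Sn}{\calS_{\rm null}}
\newcommand{\Sd}{\calS_{\rm dec}}
\newcommand{\ep}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\ee}{{\mathbf e}}
\newcommand{\op}{\operatorname}
\newcommand{\im}{\op{Im}}
\newcommand{\Sing}{\op{Sing}}
\newcommand{\ord}{\op{ord}}
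\newcommand{\grad}{\op{grad}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{conv}{Convention}

\begin{document}

\title[Points of high multiplicity on theta divisors]{The components of the vanishing gradient locus, and points of high multiplicity on theta divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every $g\ge5$ the locus of complex principally polarized abelian varieties (ppav) whose theta divisor is singular at an odd two-torsion point has exactly two irreducible components. Both have codimension $g$ in $\calA_g$, and both contain the locus of products of elliptic curves.

More generally, for all $m\le g$ we show that the points of multiplicity at least $m$ on theta divisors form a subvariety of dimension $g+(g-m)(g-m+3)/2$ of the universal family, and we list its irreducible components of this dimension. There are at most four of them. Along the way we show that the Satake boundary of any subvariety of $\calA_g$ has codimension at most $g$ in its closure.
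\end{abstract}

\maketitle

\section*{Introduction}
The ppav with a singular theta divisor form a divisor in the moduli space $\calA_g$. Debarre \cite{deb} proved that for $g\ge4$ it has two irreducible components, the theta-null divisor $\vtn$ and a second divisor $N_0'$. Much less is known about points of higher multiplicity. The basic example is the locus $\vgn\subset\calA_g$ where the gradient of some odd theta function vanishes at the origin, so that the theta divisor has multiplicity at least three at an odd two-torsion point. In genus 5 it is the union of $\calA_1\times\vtn$ and the closure of the locus of intermediate Jacobians of cubic threefolds \cite{cmf,grhu}. In arbitrary genus, Grushevsky and Salvati Manni \cite[Theorem 5]{diag} show that $\calA_1\times\vtn$ is a component of $\vgn$, and that those components which contain the locus $\calD_g=\calA_1\times\dots\times\calA_1$ have codimension $g$. This leaves open how many such components there are, and whether there are others. Our first result answers both questions.

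\begin{thm}\label{thm:grad}
For every $g\ge5$ the locus $\vgn$ has exactly two irreducible components: $\calA_1\times\vtn$, and a component $\vgn'$ containing the hyperelliptic locus. Both have codimension $g$ and contain $\calD_g$. The theta divisor of a general ppav in $\vgn'$ has exactly one point of multiplicity greater than two, and it is a triple point.
\end{thm}

We then allow arbitrary points and arbitrary multiplicities. Let $\pi:\calX_g\to\calA_g$ be the universal family, and let $\Sigma_{g,m}\subset\calX_g$ be the locus of points of multiplicity at least $m$ on the theta divisors of the fibers. It is empty for $m>g$ by \cite{kollar}. We write $\Sn$ and $\calS'$ for the components of $\Sigma_{g,2}$ lying over $\vtn$ and $N_0'$, and $\calG'$ for the component of $\Sigma_{g,3}$ lying over $\vgn'$. Taking the product with an elliptic curve, marked at the unique point of its theta divisor, maps $\calA_1\times\Sigma_{g-1,m-1}$ to $\Sigma_{g,m}$.

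\begin{thm}\label{thm:mult}
Let $1\le m\le g$ and $r=g-m$. Then
$$\dim\Sigma_{g,m}=g+\frac{r(r+3)}{2}\,.$$
The irreducible components of this dimension are exactly the loci $\calA_1^{m-i}\times\calW$, where $i\le m$ and $\calW\subset\Sigma_{r+i,i}$ is one of the following:
$$
\begin{array}{lll}
i=1:&\text{the universal theta divisor }\Sigma_{r+1,1},&r\ge0;\\
i=2:&\Sn,&r\ge1;\\
i=2:&\calS',&r\ge2;\\
i=3:&\calG',&r\ge2.
\end{array}
$$
\end{thm}

Thus $\calG'$ is the only component of maximal dimension with $m\ge3$ whose general member is indecomposable. The dimension formula for $m=3,4$ gives Conjectures 1--4 of \cite{high}. The list shows, for example, that the locus in $\vtn$ where the Hessian of the theta function vanishes has codimension $2g-2$, and that for $g\ge6$ its components of this codimension are $\calA_1^2\times\vtn$ and $\calA_1\times\vgn'$.

The proofs are by degeneration. The main difficulty is that an unknown component need not a priori reach the boundary of Mumford's partial compactification \cite{mumford}, so that degenerations of any torus rank have to be considered. We control them by a maximum principle, which also gives the following general statement.

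\begin{thm}\label{thm:satake}
Let $Z\subset\calA_g$ be an irreducible closed subvariety, with closure $\overline Z$ in the Satake compactification. Then every irreducible component of $\overline Z\setminus Z$ has dimension at least $\dim Z-g$.
\end{thm}

\begin{rem}
The boundary of $\vgn$ in the partial compactification was computed in \cite[Prop.~12]{high}, and \cite[Thm.~13]{high} deduces that $\vgn$ has codimension $g$ provided that all components, in all genera, meet this boundary. Counting components through their boundaries is the strategy of \cite{deb}. For Hodge-generic $Z$, the bound of Theorem \ref{thm:satake} for the largest boundary component can be deduced from \cite[Theorem A]{compact}. Our proof, which fixes one column of the period matrix, was suggested by the use of the loci $\{E\}\times\calA_{g-1}$ in that paper.

For $m\ge4$, Theorem \ref{thm:mult} uses the multiplicity bound of the recent preprint \cite{kmps}. The case $m\le3$ and Theorems \ref{thm:grad} and \ref{thm:satake} do not. We do not classify the components of $\Sigma_{g,m}$ of smaller dimension, and we do not study the local structure of $\vgn$ along $\calD_g$.
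\end{rem}

In Section \ref{sec:notat} we fix notation and state the results that we quote. In Section \ref{sec:degen} we describe degenerations and prove Theorem \ref{thm:satake}. In Section \ref{sec:expand} we find the leading terms of the theta function along a degeneration, and in Section \ref{sec:dim} we use them to compute $\dim\Sigma_{g,m}$. Section \ref{sec:grad} determines the components of $\vgn$. The proofs of Theorems \ref{thm:grad} and \ref{thm:mult} are completed in Section \ref{sec:top}.

\section{Notation: theta functions and multiplicity loci}\label{sec:notat}
Let $\HH_g$ be the Siegel space, and put $\ee(x)=\exp(2\pi ix)$. For a characteristic $\chi=(\ep,\de)\in\{0,1\}^{2g}$ we write
$$\theta_\chi(\tau,z)=\sum_{p\in\ZZ^g+\ep/2}\ee\left(\tfrac12\,{}^tp\tau p+{}^tp(z+\tfrac\de2)\right),$$
and $\theta=\theta_0$. By the heat equation, the $\tau$-derivatives of $\theta_\chi$ are non-zero constant multiples of its second $z$-derivatives.

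We view $\calX_g$ as the moduli orbifold of triples $(A,\Theta,x)$, where the divisor $\Theta$ defines a principal polarization and $x\in A$, up to isomorphisms and simultaneous translations of $\Theta$ and $x$. It is uniformized by $(\tau,z)\mapsto(A_\tau,\{\theta=0\},z)$. Torsion points are always taken with respect to a symmetric $\Theta$. A tilde denotes the full preimage of a subvariety in $\HH_g$ or $\HH_g\times\CC^g$. We set
$$f(r):=\dim\calX_r=r(r+3)/2,\qquad\text{so that}\qquad f(r)-f(r-1)=r+1,$$
and denote by $\Sing_m\Theta$ the set of points of $A$ at which $\Theta$ has multiplicity at least $m$.

\begin{prop}\label{prop:known}
Let $(A,\Theta)$ be a ppav of dimension $g$ with $\Sing_m\Theta\ne\emptyset$.
\begin{itemize}
\item[(a)] $\dim\Sing_m\Theta\le g-m$.
\item[(b)] If $A$ is indecomposable and $m\ge2$, then $\dim\Sing_m\Theta\le g-m-1$.
\item[(c)] If $A$ is indecomposable and $m\ge3$, then $g\ge2m-1$ and $\dim\Sing_m\Theta\le g-2m+2$.
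\end{itemize}
\end{prop}
Part (a) is due to Koll\'ar \cite[Theorem 17.13]{kollar}, and (b) to Ein and Lazarsfeld \cite{el}. For $m=3$, part (c) follows from (b) and the absence of triple points for $g=4$, see \cite{cm}. For $m\ge4$ it is a weak form of the inequality $\dim\Sing_m\Theta\le g-2m+1$ of \cite{kmps}.

Let $\calS_g$ be $\Sigma_{g,2}$ with the scheme structure given by the $g+1$ equations $\theta=\grad\theta=0$. The following facts are collected in \cite[Introduction, \S\S1--2]{fgsmv}.

\begin{prop}[\cite{deb,cvdg,ordertwo}]\label{prop:double}
The scheme $\calS_g$ has pure codimension $g+1$ in $\calX_g$. For $g\ge4$ its irreducible components are $\Sn$, $\calS'$ and $\Sd=\calA_1\times\Sigma_{g-1,1}$, and $\Sn\cap\calS'\neq\emptyset$. The theta divisor of a general member of $\vtn$ has one singular point, and that of a general member of $N_0'$ has two, $\pm p$. These are ordinary double points.
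\end{prop}
For $g=3$ the same holds with $\calS'$ omitted, and for $g=2$ we have $\calS_2=\Sn=\Sd=\calA_1^2$. This gives Theorem \ref{thm:mult} for $m=2$, and the case $m=1$ is clear.

\begin{prop}[{\cite[Theorem B]{compact}}]\label{prop:compact}
A compact subvariety of $\calA_g$ has dimension at most $\max(g-1,g^2/16)$.
\end{prop}

Let $\calG_g\subset\Sigma_{g,3}$ be the scheme defined, within the locus of odd two-torsion points, by the $g$ equations $\grad\theta_\chi(\tau,0)=0$. It maps finitely onto $\vgn$.

We write $\ord$ for the order of vanishing, and $\partial_v$ for the derivative along a constant vector field $v$. Let $\vartheta$ be a local equation of $\Theta$ at a point of multiplicity $\mu\ge1$. We call the point {\em concise} if $\ord\partial_v\vartheta=\mu-1$ for all $v\ne0$. We call it {\em nondegenerate} if $\ord(c+\partial_v)\vartheta\le\mu$ for all non-zero $(c,v)\in\CC\times\CC^g$. Neither property depends on $\vartheta$, and the first implies the second.

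\begin{lm}\label{lm:nondeg}
{\rm(a)} Ordinary double points are concise. A general point of an irreducible theta divisor is nondegenerate.

{\rm(b)} Both properties are preserved by taking the product with an elliptic curve.

{\rm(c)} The equations of $\calS_g$ have independent differentials at a nondegenerate double point. A point at which the equations of $\calG_g$ have independent differentials is a concise triple point.
\end{lm}
\begin{proof}
The first claim is clear. At a smooth point, $\ord(c+\partial_v)\vartheta\ge2$ forces $v$ to lie in the kernel of the differential of the Gauss map, which is generically finite. This proves (a). Part (b) follows from
$$(c+v_1\partial_{z_1}+\partial_v)(z_1\vartheta)=v_1\vartheta+z_1(c+\partial_v)\vartheta.$$
By the heat equation, the differential of $(c+\partial_v)\theta$ on $\HH_g\times\CC^g$ vanishes at a point of $\calS_g$ exactly when $\ord(c+\partial_v)\theta\ge3$. In the same way, the differential of $\partial_v\theta_\chi(\tau,0)$ vanishes at a point of $\calG_g$ exactly when $\ord\partial_v\theta_\chi\ge3$. This proves (c).
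\end{proof}

\section{Degenerations and the Satake boundary}\label{sec:degen}
\subsection{Limit data}
For $g=h+t$ we write
$$\tau=\begin{pmatrix}\tau'&b\\{}^tb&\omega\end{pmatrix},\qquad z=(z',w),\qquad \tau'\in\HH_h,\quad z'\in\CC^h.$$
The point $(\tau,z)$ is determined by $\tau'$ and by the two functions
$$y(n):=z'+bn,\qquad \Phi(n):={}^tn\omega n+2\,{}^tnw$$
of $n\in\ZZ^t$. In these terms
\begin{equation}\label{eq:FJ}
\theta(\tau,z)=\sum_{n\in\ZZ^t}\ee\left(\tfrac12\Phi(n)\right)\theta(\tau',y(n)).
\end{equation}
Let $\calQ$ be the space of real polynomials of degree at most two on $\RR^t$, modulo constants. Let $\calQ^+$ be the cone of those with positive definite quadratic part. We attach to $(\tau,z)$ the function
$$\phi:=\im\Phi-\|\im y\|^2\in\calQ^+,\qquad\text{where }\|x\|^2:={}^tx(\im\tau')^{-1}x.$$
Its quadratic part $S=S(\tau)$ is the Schur complement of $\im\tau'$ in $\im\tau$. If $\tau'$ converges in $\HH_h$ and the eigenvalues of $S$ tend to infinity, then $\tau$ converges in the Satake compactification to the class of $\lim\tau'$ in $\calA_h$.

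We will use the following standard changes of $(\tau,z)$, which preserve both $\tau'$ and the image in $\calX_g$. One can add to $y$ any affine map $\ZZ^t\to\ZZ^h+\tau'\ZZ^h$ without changing $\phi$. One can make $\op{Re}\Phi$ bounded without changing $y$ and $\phi$. Finally, one can compose $y$ and $\phi$ with an element of the affine group $\op{Aff}(\ZZ^t)$.

\begin{conv}\label{conv:limit}
Let $W\subset\calX_g$ be irreducible and closed, with $Z:=\pi(W)$ not compact. Let $V$ be an irreducible component of $\overline Z\setminus Z$, with general point in $\calA_h$, and put $t=g-h$. We fix $\tau_0'\in\HH_h$ representing a general point of $V$, which in particular lies on no other component of $\overline Z\setminus Z$. We denote by $B$ the corresponding ppav, and by $\Xi\subset B$ the zero divisor of $\theta(\tau_0',\cdot)$.

A {\em limit datum} is a pair consisting of an affine map $y:\ZZ^t\to B$ and a function $\phi\in\calQ^+$, for which there are $(\tau_j,z_j)\in\widetilde W$ and $\lambda_j\to\infty$ such that
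$$\tau_j'\to\tau_0',\qquad y_j\to\text{a lift of }y,\qquad\phi_j/\lambda_j\to\phi.$$
By the changes above, any lift of $y$ can be used, and we denote it again by $y$. We let $\calT\subset\calQ^+$ be the set of all $\phi$ occurring in limit data.
\end{conv}

Since $B$ is compact, the condition on $y_j$ can always be achieved by these changes, after passing to a subsequence. A diagonal argument shows that $\calT$ is a closed cone in $\calQ^+$. It is invariant under $\op{Aff}(\ZZ^t)$.

\begin{lm}\label{lm:cone}
{\rm(a)} The cone $\calT$ contains a rational point, and it is compact modulo scaling and $\op{Aff}(\ZZ^t)$.

{\rm(b)} A sequence defining a limit datum has a subsequence along which $\phi_j$ stays at bounded distance from $\calT$.
\end{lm}
\begin{proof}
Take a toroidal compactification of a level cover of $\calX_g$, see \cite[Ch.~VI]{fc} or \cite{pink}. Near the part of the boundary lying over $\calA_h$, its local coordinates are $\tau'$, $y$, and exponentials $\ee(\cdot)$ of rational linear forms in the coefficients of $\Phi$. Resolve the closure of a component of the preimage of $W$, so that the boundary becomes a normal crossing divisor.

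Consider a chart of the resolution centered at a point lying over $B$, with boundary $s_1\cdots s_l=0$. In this chart the map to $\calX_g$ is given by holomorphic $\tau'$ and $y$, and by
$$\Phi=\sum_{a=1}^l\frac{\log s_a}{2\pi i}\,\phi^{(a)}+\text{holomorphic}.$$
Here $\phi^{(a)}\in\calQ$ is rational, and its quadratic part is positive semidefinite of rank equal to the torus rank along $s_a=0$. This divisor maps to $V$, so the rank is $t$, and $\phi^{(a)}\in\calQ^+$. Every positive combination of the $\phi^{(a)}$ lies in $\calT$, and throughout the chart $\phi$ is at bounded distance from such a combination.

Finitely many such charts cover the fiber over $B$, so a sequence defining a limit datum has a subsequence that comes from one chart. By reduction theory, for large $j$ the function $\phi_j$ differs from the one given by the chart by some $\gamma_j\in\op{Aff}(\ZZ^t)$. This group acts properly discontinuously on $\calQ^+/\RR_{>0}$, where both sequences of functions are relatively compact. We can therefore assume that $\gamma_j$ is constant. This proves (b). It also shows that $\calT$ is the union of the translates of the finitely many closed cones spanned by the $\phi^{(a)}$, which proves (a).
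\end{proof}

\subsection{A maximum principle}
For $\lambda>0$ let $\rho_\lambda$ be the automorphism
$$(\tau',y,\Phi)\mapsto(\tau',y/\sqrt\lambda,\Phi/\lambda)$$
of $\HH_g\times\CC^g$. It divides $\phi$ by $\lambda$, and it also acts on $\HH_g$. We will apply the next lemma to subvarieties rescaled in this way.

\begin{lm}\label{lm:peak}
Let $X_j$ be closed analytic subsets of pure dimension $D$ of an open set $\Omega\subset\CC^N$, and let $X_\infty\subset\Omega$ be the set of subsequential limits of points of $X_j$. Let $x\in X_\infty$, and let $K\subset\Omega$ be a closed ball centered at $x$. Let $u:\Omega\to\CC^e$ be holomorphic, and let $\psi$ be continuous and plurisubharmonic on $\Omega$. If $\psi<\psi(x)$ on $\partial K\cap X_\infty\cap u^{-1}(u(x))$, then $D\le e$.
\end{lm}
\begin{proof}
Passing to a subsequence, choose $x_j\in X_j$ converging to $x$. If $D>e$, then $X_j\cap u^{-1}(u(x_j))$ has positive dimension at each of its points. By the maximum principle it contains a point of $\partial K$ at which $\psi\ge\psi(x_j)$. A limit of these points contradicts the hypothesis.
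\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:satake}]
We use Convention \ref{conv:limit} with $W=\pi^{-1}(Z)$. By Lemma \ref{lm:cone}(a) there is $c>0$ such that the quadratic part $S$ of any element of $\calT$ satisfies
\begin{equation}\label{eq:min}
\min S:=\min_{0\ne n\in\ZZ^t}{}^tnSn\ge c\,(\det S)^{1/t}.
\end{equation}
Choose a limit datum with rational quadratic part $Q$, and put $X_j=\rho_{\lambda_j}(\widetilde Z)\subset\HH_g$. Then $X_\infty$ contains $\op{diag}(\tau_0',iQ)$. For $\tau\in X_\infty$ with $\tau'$ close to $\tau_0'$ we have $\tau'\in\widetilde V$. If $\tau'=\tau_0'$, then $S(\tau)$ satisfies \eqref{eq:min}.

Let $F$ be the set of $\tau\in X_\infty$ that have $\tau'=\tau_0'$ and the same last column as $\op{diag}(\tau_0',iQ)$. On $F$ we have $Se_t=Qe_t$, where $e_t$ is the last basis vector. The lattice $M=\{n\in\ZZ^t:{}^tnQe_t=0\}$ is thus $S$-orthogonal to $e_t$, and $M\oplus\ZZ e_t$ has finite index $I$ in $\ZZ^t$. Hermite's inequality for $M$ and \eqref{eq:min} give
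$$I^2\det S=Q_{tt}\det(S|_M)\ge c'(\min S)^{t-1}\ge c''(\det S)^{(t-1)/t}.$$
Hence $\det\im\tau=\det\im\tau_0'\cdot\det S$ is bounded away from zero on $F$.

The function
$$\psi_0(\tau)=-\log\det\im\tau-\log|\det(\tau+i1_g)|$$
is strictly plurisubharmonic on $\HH_g$. All singular values of $\tau+i1_g$ are at least one, so the sets $F\cap\{\psi_0\ge\text{const}\}$ are bounded. By the lower bound for $\det\im\tau$ they are compact. Thus $\psi_0|_F$ attains its maximum at some point $x$.

We apply Lemma \ref{lm:peak} near $x$, with $\psi=\psi_0-\epsilon|\tau-x|^2$ for small $\epsilon>0$. For $u$ we take the $g$ entries of the last column, together with $\dim V$ functions of $\tau'$ that have $\tau_0'$ as an isolated common zero on $\widetilde V$. We obtain $\dim Z\le g+\dim V$.
\end{proof}

\section{Expansions of theta functions near the boundary}\label{sec:expand}
Along a degeneration, the leading terms of \eqref{eq:FJ} are indexed by the lattice points at which $\phi$ is minimal. These are the vertices of a Delaunay cell, as in \cite{an}. For a finite set $P\subset\RR^t$ let $\dim P$ be the dimension of its affine span. Let $d(P)$ be the least $d$ such that every function on $P$ is the restriction of a polynomial of degree at most $d$. The next lemma combines the classical fact that the vertices of a Delaunay cell are distinct modulo 2 with a standard argument for Reed--Muller codes.

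\begin{lm}\label{lm:cell}
Let $P$ be the set of minima of $\phi\in\calQ^+$ on an affine lattice $\Lambda$ of rank $t$, and let $d=d(P)$.
\begin{itemize}
\item[(a)] We have $d\le\dim P$ and $2^d\le|P|\le2^{\dim P}$. Moreover, $P$ imposes at least $1+d+\binom d2$ conditions on polynomials of degree at most two.
\item[(b)] Suppose that $d=\dim P=t-1$. Write the span of $P$ as $\{\ell=0\}$, with $\ell:\Lambda\to\ZZ$ affine and surjective. Then the set $P'$ of minima of $\phi$ on $\Lambda\cap\{\ell\ne0\}$ lies in $\{\ell=\pm1\}$, and $d(P')\le\dim P'$.
\end{itemize}
\end{lm}
\begin{proof}
(a) Identify the points of $\Lambda$ in the span of $P$ with $\ZZ^s$. The points of $P$ are distinct modulo 2, since otherwise a midpoint would be a lattice point with a smaller value of $\phi$. By the definition of $d$ there is a function $c:P\to\ZZ$, with coprime values, orthogonal to all polynomials of degree less than $d$.

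The monomials $n^I=\prod_{a\in I}n_a$, for $I\subset\{1,\dots,s\}$, span the $\ZZ/2$-valued functions on $(\ZZ/2)^s$. So $\sum_Pc(n)n^I$ is odd for some $I$, which we take to be minimal. Then $d\le|I|\le s$. For $J,J'\subset I$ the sum $\sum_Pc(n)n^Jn^{I\setminus J'}$ is odd exactly when $J\supset J'$. The matrix of these sums is therefore invertible, and the monomials $n^J$ with $J\subset I$ are linearly independent on $P$. All the claims follow.

(b) We may assume that $0\in P$ and $\phi(0)=0$. Put $\Lambda_0=\Lambda\cap\{\ell=0\}$. By (a), $P$ represents all classes of $\Lambda_0/2\Lambda_0$. Iterating this gives $2^{-a}\Lambda_0\subset\op{conv}(P)+\Lambda_0$ for all $a$, so the translates of $\op{conv}(P)$ by $\Lambda_0$ cover the hyperplane.

Let $n\in\Lambda$ have $k:=|\ell(n)|\ge2$. Then $n/k\in e+\op{conv}(P)$ for some $e\in\Lambda$ with $\ell(e)=\pm1$. The affine function $\alpha=\phi-\phi(\cdot-e)$ is at most $\phi$ on $\Lambda$, with equality on $e+P$. Hence
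$$\min_{e+P}\phi\le\alpha(n/k)=\tfrac1k\alpha(n)+\tfrac{k-1}k\alpha(0)\le\phi(n)/k<\phi(n),$$
and $n\notin P'$. It follows that $P'$ is the set of minima of $\phi$ on the affine lattice where $\ell$ is odd, to which (a) applies.
\end{proof}

\begin{conv}\label{conv:type}
In the setting of Convention \ref{conv:limit}, choose $\phi\in\calT$ whose set $P\subset\ZZ^t$ of minima has the fewest elements. If $P$ spans a hyperplane $\{\ell=0\}$, choose $\phi$ with this $P$ so that the set $P'$ of minima outside the hyperplane has the fewest elements. Otherwise put $P'=P$.

Let $L\subset\calQ$ be the space of functions that are constant on $P$ and constant on $P'$. The functions in $\calQ^+$ that give the same sets $P$ and $P'$ form an open convex cone $\sigma\subset L$. Sets of minima can only shrink under small perturbations, so $\sigma\cap\calT$ is open in $\calT$. We call a limit datum $(y,\phi)$ {\em typical} if $\phi\in\sigma$.
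\end{conv}

Take a sequence defining a typical limit datum. By Lemma \ref{lm:cone}(b) and the openness of $\sigma\cap\calT$, we may assume that $\phi_j$, and hence $\im\Phi_j$, stays at bounded distance from $L$. Fix a base point $n_0$ in each of the sets $P$ and $P'$. After passing to a subsequence, the limits
$$a_n:=\lim_j\ee\left(\tfrac12\Phi_j(n)-\tfrac12\Phi_j(n_0)\right),\qquad n\in P\cup P',$$
exist and are {\em non-zero}. Here $n_0$ is the base point of the set containing $n$.

\begin{lm}\label{lm:relations}
Let $\eta_{j,n}(\xi)$, for $n\in\ZZ^t$, be holomorphic functions on a fixed ball around the origin, with $|\eta_{j,n}|\le\exp(C(1+|n|^2))$ and $\lim_j\eta_{j,n}=\eta_n$. Suppose that for every $j$ the function
$$\sum_n\ee\left(\tfrac12\Phi_j(n)+{}^tn\upsilon\right)\eta_{j,n}(\xi)$$
has order at least $m$ at $(\xi,\upsilon)=0$. Then for every polynomial $p$
\begin{equation}\label{eq:rel1}
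\ord\sum_{n\in P}a_np(n)\eta_n\ge m-\deg p.
\end{equation}
In particular $\ord\eta_n\ge m-d(P)$ for all $n\in P$. If $\dim P=t-1$, then also
\begin{equation}\label{eq:rel2}
\ord\sum_{n\in P'}a_n\ell(n)p(n)\eta_n\ge m-1-\deg p,
\end{equation}
and $\ord\eta_n\ge m-1-d(P')$ for all $n\in P'$.
\end{lm}
\begin{proof}
Apply the operator $p(\partial_\upsilon/2\pi i)$, set $\upsilon=0$, and divide by $\ee(\Phi_j(n_0)/2)$. We have $\im\Phi_j/\lambda_j\to\phi$. So there is $c>0$ such that, for large $j$ and all $n\notin P$,
$$\im\left(\Phi_j(n)-\Phi_j(n_0)\right)\ge c\lambda_j(1+|n|^2).$$
Thus the sum of the terms with $n\notin P$ tends to zero, and we get \eqref{eq:rel1}. Using $\ell p$ in place of $p$ removes the terms with $\ell(n)=0$, and gives \eqref{eq:rel2} in the same way. For the bounds on $\ord\eta_n$, choose $p$ vanishing at all but one of the points.
\end{proof}

If $W\subset\Sigma_{g,m}$, then by \eqref{eq:FJ} the lemma applies to $\eta_{j,n}(\xi)=\theta(\tau_j',y_j(n)+\xi)$. The limits are
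$$\theta_n(\xi):=\theta(\tau_0',y(n)+\xi),$$
and $\mu(n):=\ord\theta_n$ is the multiplicity of $\Xi$ at $y(n)$. This restricts the position of the points $y(n)$. We now show that two of these points suffice to bound the dimension of $W$.

\begin{prop}\label{prop:estimate}
Suppose that $\dim P\ge t-1$. Fix $n\in P$ and $n'\in P'$, and let $Y\subset B\times B$ be the Zariski closure of the set of pairs $(y(n),y(n'))$ given by typical limit data. Then
$$\dim W\le\dim V+\dim Y+\dim L,$$
and the inequality is strict if $\sigma\not\subset\calT$.
\end{prop}
\begin{proof}
Take a typical limit datum, with function $\phi_0$, and a defining sequence with $\op{Re}\Phi_j$ bounded. Let $X_j$ be the image of $\widetilde W$ under the closed embedding
$$\left(\rho_{\lambda_j},\,y(n),\,y(n')\right):\HH_g\times\CC^g\longrightarrow(\HH_g\times\CC^g)\times\CC^{2h}.$$
We write $(\tau',\hat y,\hat\Phi,c)$ for the coordinates on the target. The defining sequence gives a point $x=(\tau_0',0,i\phi_0,c_0)\in X_\infty$. At all points of $X_\infty$ we have $\hat y(n)=\hat y(n')=0$.

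Let $u$ consist of the following functions:
\begin{itemize}
\item $\dim V$ functions of $\tau'$ with an isolated common zero at $\tau_0'$ on $\widetilde V$;
\item $\dim Y$ functions of $c$ with an isolated common zero at $c_0$ on the preimage of $Y$ in $\CC^{2h}$;
\item $\Pi(\hat\Phi)$, where $\Pi$ is the complexification of a linear projection $\calQ\to L$.
\end{itemize}
Let $K$ be a small closed ball around $x$, and put $F=K\cap X_\infty\cap u^{-1}(u(x))$. A point of $F$ has $\tau'=\tau_0'$. It therefore gives a limit datum with
$$\phi=\im\hat\Phi-\|\im\hat y\|^2\qquad\text{and}\qquad(y(n),y(n'))=c\ \text{ in }B\times B.$$
As $\phi$ is close to $\phi_0$, this datum is typical. Hence $\phi\in L$ and $c=c_0$.

Consider the pluriharmonic function
$$\Psi=\sum_{v\in P}\im\big(\hat\Phi(v)-\hat\Phi(n)\big)+\sum_{v\in P'}\im\big(\hat\Phi(v)-\hat\Phi(n')\big).$$
On $F$ it equals $\sum_P\|\im\hat y(v)\|^2+\sum_{P'}\|\im\hat y(v)\|^2$, so it is non-negative. Since $P\cup P'$ affinely spans $\RR^t$, at a point of $F$ with $\Psi=0$ we have $\im\hat y=0$. There $\im\hat\Phi=\phi=\Pi(\phi)=\phi_0$, so the point differs from $x$ by a real vector.

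Put $\psi_1=-\op{Re}\sum_a(\zeta_a-x_a)^2$, where $\zeta_a$ runs over all the coordinates. This pluriharmonic function is negative on $F\cap\partial K\cap\{\Psi=0\}$. By compactness, $\psi=\psi_1-N\Psi$ is negative on $F\cap\partial K$ for large $N$, while $\psi(x)=0$. Lemma \ref{lm:peak} gives the inequality.

If $\sigma\not\subset\calT$, join a point of $\sigma\cap\calT$ to a point of $\sigma\setminus\calT$ by a segment, with direction $\phi_1$. Take for $\phi_0$ the last point of the segment that lies in $\calT$, and replace $\Pi$ by its composition with $L\to L/\RR\phi_1$. This saves one function. At points of $F$ with $\Psi=0$ we now have $\im\hat\Phi=\phi_0+\kappa\phi_1$ with $\kappa\le0$, and if $\kappa=0$ the point differs from $x$ by a real vector. Extend $\kappa$ to an affine function of $\im\hat\Phi$. Then Lemma \ref{lm:peak} applies to $\psi=\psi_1+N'\kappa-N\Psi$ with $N\gg N'\gg0$.
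\end{proof}

\section{The dimension of the multiplicity loci}\label{sec:dim}
\begin{prop}\label{prop:dim}
For $1\le m\le g$ and $r=g-m$ we have $\dim\Sigma_{g,m}=g+f(r)$. If $m\ge3$ and $W$ is a component of this dimension, then one of the following holds:
\begin{itemize}
\item[(a)] $W=\calA_1\times W'$, where $W'$ is a component of $\Sigma_{g-1,m-1}$ of maximal dimension;
\item[(b)] a general member of $Z=\pi(W)$ is indecomposable, $Z$ is not compact, and $t=1$ for every component $V$ of $\overline Z\setminus Z$.
\end{itemize}
\end{prop}
\begin{proof}
The locus $\calA_1^{m-1}\times\Sigma_{r+1,1}$ has dimension $g+f(r)$. For the rest we use induction on $g$, and we may assume that $m\ge3$. Let $W$ be a component with $\dim W\ge g+f(r)$.

\smallskip
\noindent{\em Decomposable ppav.} If $Z$ consists of products, then $W$ lies in the image of some $\Sigma_{g_1,m_1}\times\Sigma_{g_2,m_2}$, with $m_1+m_2=m$ and $0\le m_a\le g_a$. Put $r_a=g_a-m_a$. Then $\dim\Sigma_{g_a,m_a}\le g_a+f(r_a)$, with strict inequality if $m_a=0$. Therefore
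$$\dim W\le g+f(r_1)+f(r_2)=g+f(r)-r_1r_2.$$
So equality holds, both $m_a$ are positive, and, say, $r_1=0$. Since $\Sigma_{g_1,g_1}=\calA_1^{g_1}$ by Proposition \ref{prop:known}(a),(b), we are in case (a).

From now on a general member of $Z$ is indecomposable. By Proposition \ref{prop:known}(c), the fiber dimension $k=\dim W-\dim Z$ and the multiplicity satisfy
$$k\le2r+2-g\le r-1,\qquad m\le r+1.$$
Thus $\dim Z>g+r(r+1)/2>\max(g-1,g^2/16)$, and $Z$ is not compact by Proposition \ref{prop:compact}. We adopt Conventions \ref{conv:limit} and \ref{conv:type}. As $B$ is general in $V$, whenever $\Sing_\mu\Xi$ is non-empty we have
\begin{equation}\label{eq:fiber}
\dim V+\dim\Sing_\mu\Xi\le\dim\Sigma_{h,\mu}.
\end{equation}

\smallskip
\noindent{\em Two applications of Theorem \ref{thm:satake}.} That theorem gives $\dim W\le g+\dim V+k$. If $t\ge m$, then $h\le r$ and $\dim V\le r(r+1)/2=f(r)-r$. This gives $\dim W<g+f(r)$, a contradiction. Hence $t\le m-1\le r$.

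If $d(P)\le t-2$, then $t\ge2$, and by Lemma \ref{lm:relations} the divisor $\Xi$ has a point of multiplicity at least $m-t+2=h-(r-2)$. By \eqref{eq:fiber} and induction, $\dim V\le h+f(r-2)=h+f(r)-2r-1$. This gives $\dim W\le h+f(r)+1<g+f(r)$, again a contradiction.

Therefore $t-1\le d(P)\le\dim P$, and Proposition \ref{prop:estimate} applies. When $\dim P=t$ we use it with $n'=n$. If $d(P)=t-1$ and $\dim P=t$, then $\dim L\le2t$ by Lemma \ref{lm:cell}(a), and $\mu(n)\ge m-t+1$. Thus
$$\dim W\le h+f(r-1)+2t=g+f(r)+t-r-1<g+f(r),$$
which is impossible. Two cases remain.

\smallskip
\noindent{\em Case I: $d(P)=\dim P=t$.} Here $\dim L\le t$ and $\mu(n)\ge m-t$, so
\begin{equation}\label{eq:I}
\dim V+\dim Y\le\dim\Sigma_{h,m-t}=h+f(r).
\end{equation}
Hence $\dim W\le g+f(r)$. All these inequalities must then be equalities, so $\dim L=t$ and $\sigma\subset\calT$.

Suppose that $t\ge2$. The closure of $\sigma$ contains no line, so $\sigma$ has a non-zero boundary point $\phi_1\in L$. If $\phi_1$ were in $\calQ^+$, its set of minima would strictly contain $P$. This is impossible, as $|P|=2^t$. So the quadratic part of $\phi_1$ is semidefinite and degenerate. It is non-zero because $P$ spans $\RR^t$.

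For $\phi_0\in\sigma$ and $\kappa>0$ let $Q_\kappa$ be the quadratic part of $\phi_0+\kappa\phi_1\in\sigma$. The squared $Q_\kappa$-diameter of $P$ grows linearly in $\kappa$, while $(\det Q_\kappa)^{1/t}=o(\kappa)$. But the diameter of $P$ is at most twice the covering radius, so the ratio of these two quantities is bounded on $\calT$ by Lemma \ref{lm:cone}(a). This contradiction shows that $t=1$.

\smallskip
\noindent{\em Case II: $d(P)=\dim P=t-1$.} Put $s=\dim P'$. By Lemma \ref{lm:cell}(a), the polynomials of degree at most two vanishing on $P$ form a space of dimension at most $2t$. This space contains the products of $\ell$ with affine functions, so its restriction to $P'$ has dimension at least $s+1$. Hence $\dim L\le2t-s$.

By Lemmas \ref{lm:relations} and \ref{lm:cell}(b) we have $\mu(n)\ge m-t+1$ and $\mu(n')\ge m-1-s$. Then \eqref{eq:fiber} and Proposition \ref{prop:known}(a) give
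\begin{equation}\label{eq:II}
\dim V+\dim Y\le\dim\Sigma_{h,m-t+1}+h-(m-1-s)=h+f(r)-t+s.
\end{equation}
Again $\dim W\le g+f(r)$, all the inequalities are equalities, and $\sigma\subset\calT$. By Lemma \ref{lm:cell}(b), $\phi_0+\kappa\ell^2\in\sigma$ for all $\phi_0\in\sigma$ and $\kappa>0$. The determinant of its quadratic part tends to infinity with $\kappa$. If $t\ge2$ the minimum of this quadratic part stays bounded, contradicting \eqref{eq:min}. So $t=1$.
\end{proof}

\section{The vanishing gradient locus}\label{sec:grad}
The scheme $\calG_g$ is defined by $g$ equations, so its components have dimension at least $\binom g2=g+f(g-3)$. By Proposition \ref{prop:dim} they are components of $\Sigma_{g,3}$ of maximal dimension. The only one that falls under case (a) is $\calP_g:=\calA_1\times\Sn$. In particular $\calG_g=\calP_g$ for $g=3,4$, by Proposition \ref{prop:known}(c).

\subsection{The boundary in the partial compactification}
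We recall the computation of \cite[Prop.~12]{high}. Let $t=1$ and $h=g-1$. Let $\chi=(\ep,\de)$ be odd, and let $\chi'$ consist of the first $h$ entries of $\ep$ and $\de$. We expand $\theta_\chi$ as in \eqref{eq:FJ}, with $n\in\ZZ+\ep_g/2$. Opposite values of $n$ contribute equally to the gradient at the origin.

If $\ep_g=1$, put $q=\ee(\omega)$. After removing non-zero factors, the equations $\grad\theta_\chi(\tau,0)=0$ become
\begin{equation}\label{eq:first}
\grad\theta_{\chi'}(\tau',b/2)+O(q)=0,\qquad\theta_{\chi'}(\tau',b/2)+O(q)=0.
\end{equation}
If $\ep_g=0$, put $q=\ee((\omega+\de_g)/2)$. The equations become
\begin{equation}\label{eq:second}
\grad\theta_{\chi'}(\tau',0)+O(q)=0,\qquad\theta_{\chi'}(\tau',b)+O(q)=0.
\end{equation}
Both systems are holomorphic across $q=0$. We call their solutions with $q=0$ boundary points of the first and of the second kind.

Modulo the stabilizer of the cusp in $\op{Sp}(2g,\ZZ)$, which acts also on $\chi$, the boundary points of the first kind form $\calS_h$. Indeed, adding a period to $b$ shifts $\chi'$ by the corresponding half-period, and $\de_g$ is determined by parity. The boundary points of the second kind form the family
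$$\calB_h=\{(B,\Xi,x,b):(B,\Xi,x)\in\calG_h,\ x+b\in\Xi\}.$$
Both $\calS_h$ and $\calB_h$ have pure dimension $\binom g2-1$. Thus no component of the solution set of \eqref{eq:first} or \eqref{eq:second} lies in $q=0$. Moreover, if the closure of a component of $\calG_g$ contains a boundary point, then it contains a whole irreducible component of $\calS_h$ or of $\calB_h$ through that point.

\subsection{The two components}
\begin{prop}\label{prop:two}
For $g\ge5$ the scheme $\calG_g$ has exactly two irreducible components, $\calP_g$ and a component $\calG'=\calG'_g$ whose closure contains $\calS'\subset\calS_{g-1}$. A general point of $\calG'$ is a concise triple point on an indecomposable ppav, whose theta divisor is smooth at all other odd two-torsion points.
\end{prop}
\begin{proof}
We use induction on $g$. We first show that every component $W$ of $\calG_g$ has a boundary point of the first kind. For $\calP_g$, let the elliptic curve degenerate. Any other $W$ has some boundary point by Proposition \ref{prop:dim}(b), so we may assume that its closure contains a component $D$ of $\calB_h$.

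This $D$ dominates a component $G$ of $\calG_h$, which is $\calP_h$ or $\calG_h'$. For a general point $(B,\Xi,x)$ of $G$, every component of $\Xi$ passes through $x$. Hence $D$ contains the section $b=0$ over $G$. We now let the point of this section tend to a boundary point of $G$ of the first kind.

To describe the limit, write
$$\tau=\begin{pmatrix}\tau''&b_1&b_2\\{}^tb_1&\omega_1&\nu\\{}^tb_2&\nu&\omega_2\end{pmatrix},\qquad q_1=\ee(\omega_1),\qquad q_2=\ee((\omega_2+\de_g)/2),$$
where $\tau''\in\HH_{g-2}$, $\ep_{g-1}=1$ and $\ep_g=0$. Let $\vartheta$ be the theta function of $\tau''$ with the characteristic obtained by truncating $\chi$. Divide the gradient by $q_1^{1/8}$, and divide its last entry also by $q_2$. The resulting equations are holomorphic across $q_1q_2=0$. For $q_1=q_2=0$ they read
\begin{gather*}
\grad\vartheta(b_1/2)=0,\qquad\vartheta(b_1/2)=0,\\
\ee(\nu)\,\vartheta(b_1/2+b_2)=\vartheta(b_1/2-b_2).
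\end{gather*}
The first line defines $\calS_{g-2}$. For each of its points, the second line is a non-trivial condition on $(b_2,\nu)$. So the solutions with $q_1=q_2=0$ have dimension at most
$$\tbinom{g-1}2-1+(g-2)=\tbinom g2-2.$$

In these coordinates the closure of the preimage of $W$ is a union of components of the solution set, of dimension $\binom g2$. The limit constructed above is a point of this closure with $q_1=q_2=0$. Its intersection with $q_1=0$ is thus non-empty of dimension $\binom g2-1$, and contains a point with $q_2\ne0$. This is a boundary point of $W$ of the first kind.

So the closure of every component of $\calG_g$ contains one of $\Sn$, $\Sd$, $\calS'$. By Proposition \ref{prop:double} and Lemma \ref{lm:nondeg}, the equations \eqref{eq:first} have independent differentials at a general point of each of these three loci. Each of them therefore lies in the closure of exactly one component of $\calG_g$, and a general point of that component is a concise triple point.

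The closure of $\calP_g$ contains $\Sn$, obtained by degenerating the elliptic curve. It also contains $\Sd$, obtained by degenerating the other factor with $\ep_g=1$, since the leading term of its theta constant is then a theta function of genus $g-2$ evaluated at $b/2$. It does not contain $\calS'$, because a general member of $N_0'$ is indecomposable and has no vanishing theta-null. Hence there is exactly one further component $\calG'$, and it falls under case (b) of Proposition \ref{prop:dim}.

Finally, let $(\tau',b)$ be a general point of $\calS'$, and suppose that it is a boundary point for a second odd characteristic. This point is not of the second kind, since the theta divisor of $\tau'$ has only double points. If it is of the first kind, the two singular points $\pm p$ differ by a point of order two. Then $p$ has order exactly four along all of $\calS'$, contradicting $\calS'\cap\Sn\ne\emptyset$. Thus no other gradient vanishes at the points of $\calG'$ near this boundary point, and the last claim follows.
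\end{proof}

\section{The components of maximal dimension}\label{sec:top}
Suppose that Theorem \ref{thm:mult} holds for $m=3$ in some genus $g\ge5$. Any point of multiplicity at least three on a general member of $\pi(\calG')$ lies on a component of $\Sigma_{g,3}$ of maximal dimension. By indecomposability this component is $\calG'$, and Proposition \ref{prop:two} gives:
\begin{itemize}
\item[$(*)$] the theta divisor of a general member of $\pi(\calG')$ has exactly one point of multiplicity at least three.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:mult}]
The loci in the list are irreducible of dimension $g+f(r)$. We use induction on $g$, so that $(*)$ is available in lower genus. By Proposition \ref{prop:dim}, it remains to show that a component $W$ as in case (b) has $m=3$ and lies in $\calG_g$.

We return to the proof of that proposition, now with $t=1$. We choose $\tau_0'$ block-diagonal according to the decomposition of $B$ into indecomposable factors. Up to $\op{Aff}(\ZZ)$ there are three possibilities for $P$ and $P'$. In each of them, any functions $\eta_n$ as in Lemma \ref{lm:relations} satisfy $\ord\eta_0\ge\mu_0$ and $\ord\eta_1\ge\mu_1$, with the following values.
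$$
\begin{array}{l|cccc}
&P&P'&\mu_0&\mu_1\\ \hline
\text{I}&\{0,1\}&\{0,1\}&m-1&m-1\\
\text{IIa}&\{0\}&\{1\}&m&m-1\\
\text{IIb}&\{0\}&\{1,-1\}&m&m-2
\end{array}
$$

Equality holds in \eqref{eq:I} or \eqref{eq:II}. In case I, the closure of the set of points $y(0)$ of typical limit data therefore contains a component $Y_0$ of $\Sing_{\mu_0}\Xi$ that gives equality in \eqref{eq:fiber}. In cases IIa and IIb, $Y$ contains $Y_0\times Y_1$, where $Y_0$ is of the same kind and $Y_1$ is a component of $\Sing_{\mu_1}\Xi$ of codimension $\mu_1$ in $B$. Since $B$ is general in $V$, the variety $Y_0$ is a component of a general fiber of some component $W'\subset\Sigma_{h,\mu_0}$ of maximal dimension. By induction,
$$W'=\calA_1^e\times\calW,\qquad B=E_1\times\dots\times E_e\times B',\qquad\mu_0=e+i,$$
with $\calW$ and $i$ as in the list and $(B',\Xi')$ indecomposable.

We choose a typical limit datum with $y(0)$ general in $Y_0$ in case I, and with $(y(0),y(1))$ general in $Y_0\times Y_1$ otherwise. Then $y(0)$ is a nondegenerate point of multiplicity $\mu(0)=\mu_0$, by Lemma \ref{lm:nondeg} and Propositions \ref{prop:double} and \ref{prop:two}. We also have $\mu(1)=\mu_1$. In case I this holds because $\Xi'$ has no point of multiplicity greater than $i$. In the other cases it follows from Proposition \ref{prop:known}(a).

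By perturbing the defining sequence inside $\widetilde W$, we can assume that all $\tau_j$ are indecomposable. If $W\not\subset\calG_g$, we can also assume that no $z_j$ is an odd two-torsion point. We pass to subsequences without comment.

\smallskip
\noindent{\em Step 1: $y(1)$ does not project to the theta point of any elliptic factor of $B$.}
Suppose that it does, say for the first factor. Since $y(0)$ does as well, we can lift $y$ so that its first coordinate is constant, equal to $(1+(\tau_0')_{11})/2$. Then the vectors
$$\varsigma_j=\left(z_1-\tfrac12(1+\tau_{11}),\ \tau_{12},\dots,\tau_{1h},\ \tau_{1g}\right),$$
evaluated at $(\tau_j,z_j)$, tend to zero. They are non-zero by indecomposability. Let $(c,v,\kappa)\in\CC\times\CC^{h-1}\times\CC$ be the limit of $\varsigma_j/|\varsigma_j|$.

For $\xi\in\CC^{h-1}$, the function $\theta(\tau',y(n)+(0,\xi))$ vanishes identically when $\varsigma=0$. By the Schwarz lemma, the functions
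$$\eta_{j,n}(\xi)=\theta(\tau_j',y_j(n)+(0,\xi))/|\varsigma_j|$$
satisfy the hypotheses of Lemma \ref{lm:relations}. By the heat equation their limits are, up to a non-zero constant,
$$\eta_n=\left(2\pi i(c+n\kappa)+\partial_v\right)\theta_n^*,$$
where $\theta^*_n$ is the analogue of $\theta_n$ for the product of the remaining factors of $B$. For $n=0,1$ we have $\ord\theta_n^*=\mu_n-1$ and $\ord\eta_n\ge\mu_n$. Since $\theta_0^*$ defines a nondegenerate point, the case $n=0$ gives $c=v=0$. The case $n=1$ then gives $\kappa=0$, a contradiction.

As $\mu_1\ge1$, it follows that $\dim B'\ge2$, and that $\mu_1$ is the multiplicity of $\Xi'$ at the projection $y'(1)\in B'$ of $y(1)$.

\smallskip
\noindent{\em Step 2: in case I we have $y(1)\ne y(0)$.}
Otherwise we can lift $y$ so that $b_j\to0$. With $q=\ee(\omega)$ and $x=\ee(w+\omega/2)$, formula \eqref{eq:FJ} becomes
$$\theta(\tau,z+(\xi,0))=\sum_nq^{n(n-1)/2}x^n\,\theta(\tau',z'+nb+\xi).$$
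Relation \eqref{eq:rel1} with $p=1$ gives $a_1=-a_0$, that is, $x_j\to-1$. The series vanishes identically for $(x,b)=(-1,0)$, and at $q=0$ its linear part in $(x+1,b)$ is $(x+1-\partial_b)\theta$. We have $b_j\ne0$ by indecomposability. Dividing by $|(x_j+1,b_j)|$ and passing to the limit, we find $(c,v)\ne0$ with $\ord(c+\partial_v)\theta_0\ge m>\mu_0$. This contradicts the nondegeneracy of $y(0)$.

\smallskip
\noindent{\em Step 3: $m=3$, the point $y(0)$ is concise, and $z_j-z_j^0\to0$ for some odd half-periods $z_j^0$ of $\tau_j$.}
In case I, Step 1 gives $e+i=\mu_1\le i$. So $e=0$, and $i=m-1$ is $2$ or $3$. By Step 2, $\Xi$ has two distinct points of multiplicity $i$. By Proposition \ref{prop:double} and $(*)$, this forces $\calW=\calS'$, $m=3$ and $y(1)=-y(0)$. We lift $y$ so that the last equality holds in $\CC^h$. Then $z_j'+b_j/2\to0$ and $\theta_1(\xi)=\theta_0(-\xi)$. As $\theta_0$ and $\theta_1$ have the same quadratic term, \eqref{eq:rel1} again gives $\ee(w_j+\omega_j/2)\to-1$. We take $z_j^0=\frac12(-b_j,k_j-\omega_j)$ with suitable odd integers $k_j$.

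In cases IIa and IIb, Step 1 shows that $\Sing_{\mu_1}\Xi'$ has codimension $\mu_1$ in $B'$. Proposition \ref{prop:known}(b) gives $\mu_1=1$. So we are in case IIb with $m=3$, and $Y_1$ is the preimage of $\Xi'$. By Lemma \ref{lm:relations} the point $y(-1)=2y(0)-y(1)$ lies on $\Xi$. Like $y(1)$, it does not project to the theta point of any $E_a$, so $2y'(0)-y'(1)\in\Xi'$. This holds on a Zariski dense subset of $Y_0\times Y_1$, and hence $2y'(0)-\Xi'=\Xi'$. Thus $y'(0)$ is a two-torsion point, and $W'$ is $\calP_h$ or $\calG_h'$.

It follows that $y(0)=(\tau_0'\ep+\de)/2$ is a concise triple point, for some odd $\chi=(\ep,\de)$. Write $b=y(1)-y(0)$. Up to a common non-zero factor,
$$\grad\theta_{\pm1}(0)=\ee(\mp\,{}^t\ep b/2)\,\grad\theta_\chi(\tau_0',b)\ne0.$$
Relation \eqref{eq:rel2} with $p=1$ now gives $\lim\ee(2w_j)=a_1/a_{-1}=\ee({}^t\ep b)$. We take $z_j^0=\frac12(\tau_j'\ep+\de,\ {}^t\ep b_j+k_j)$ with suitable integers $k_j$.

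\smallskip
\noindent{\em Step 4: $W\subset\calG_g$.}
Otherwise $\varsigma_j:=2(z_j-z_j^0)$ is non-zero. Let $(v,\kappa)\in\CC^h\times\CC$ be the limit of $\varsigma_j/|\varsigma_j|$. The point $z_j-\varsigma_j$ is congruent to $-z_j$, so it also has multiplicity at least three. We apply Lemma \ref{lm:relations} to the expansion of
$$\big(\theta(\tau_j,z_j+\cdot)-\theta(\tau_j,z_j-\varsigma_j+\cdot)\big)/|\varsigma_j|,$$
for which $\eta_n=(2\pi in\kappa+\partial_v)\theta_n$. Since $\ord\eta_0\ge\mu_0$ and $y(0)$ is concise, we get $v=0$, and hence $\kappa\ne0$.

In case I, relation \eqref{eq:rel1} with $p=1$ gives $\ord\theta_1\ge3$, while $\mu(1)=2$. In case IIb, relation \eqref{eq:rel2} for $\eta_n$ and for $\theta_n$ shows that both $a_1\theta_1\pm a_{-1}\theta_{-1}$ have order at least two, while $\mu(1)=1$. These contradictions prove that $W\subset\calG_g$, and so $W=\calG'$ by Proposition \ref{prop:two}.
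\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:grad}]
The map $\calG_g\to\vgn$ is finite and surjective. By Proposition \ref{prop:two}, the components of $\vgn$ are $\calA_1\times\vtn$ and $\vgn':=\pi(\calG')$, both of codimension $g$. They are distinct, as a general member of the second is indecomposable. The last claim of the theorem follows from $(*)$ and Proposition \ref{prop:two}.

A hyperelliptic curve of genus $g\ge5$ has a theta characteristic with exactly three independent sections, namely $2g^1_2$ plus $g-5$ distinct Weierstrass points. Its Jacobian thus lies in $\vgn$, and being indecomposable it lies in $\vgn'$. Finally, $\calD_g$ is contained both in the closure of the hyperelliptic locus and in $\calA_1\times\vtn$.
\end{proof}

\end{document}
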